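\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Pj}{\mathbb P}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}

\title{On linearization of finite group actions\\ on the affine three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every polynomial involution of $\mathbb C^3$ is conjugate to a linear map. More generally, every action on $\mathbb C^3$ of a finite abelian group without elements of order four is linearizable.

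This is deduced from a theorem on arbitrary finite groups: a non-linearizable action preserves a fibration by planes or Danielewski surfaces, and preserves no ruling of its generic fibre. As an application, for $n\geq2$ the ring $\mathbb C[X,Y,Z,T]/(X^n+F(Y,Z,T))$ is a polynomial ring only when $F$ is a variable.

\smallskip\noindent
{\bf Keywords.} Linearization problem, involution, exponential map, degree function, Danielewski surface, toric degeneration.
\end{abstract}

\section{Introduction}

In this paper $k=\mathbb C$, $B=k^{[3]}$ is the polynomial ring in three variables, and $\Omega$ is the standard volume form on $\A^3=\Spec B$. By a {\it kernel} we mean the ring of invariants of a non-trivial exponential map, or equivalently the kernel of a non-zero locally nilpotent derivation. A subgroup $G$ of $\Aut_k(B)$ is {\it linearizable} if $B$ has a system of variables whose linear span is $G$-stable.

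Kambayashi \cite{Ka} asked whether every action of a reductive group on $\A^n$ is linearizable. This is true for $n\leq2$ and false for $n\geq4$ \cite{Sc}, even for finite groups \cite{MP}. The recent counterexample to cancellation \cite{OA} yields a non-linearizable involution of $\A^5$. In dimension three, $k^*$-actions are linearizable by the work of Kaliman, Koras, Makar-Limanov and Russell \cite{KKMR}, and Kraft and Russell \cite{KR} extended this to faithful actions of all non-finite reductive groups. Finite subgroups were known to be linearizable when they consist of triangular \cite{KK} or, more generally, tame automorphisms \cite{LP}. The question for an arbitrary automorphism of finite order is among the problems in Kraft's report \cite{Kr}; see \cite{NU} for a recent statement of it. It has remained open even for involutions of $\A^3$.

Following Daigle \cite{D2}, call $f\in B$ {\it basic} if its generic fibre is a surface $gh=P(r)$ over $k(f)$, with $\deg P\geq1$. We prove the following.

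\medskip\noindent
\textbf{Theorem A.} (Invariant fibrations, Section \ref{SA})

\noindent
Let $G$ be a finite subgroup of $\Aut_k(B)$ which is not linearizable. Then there is a basic polynomial $f$ such that $k[f]$ is $G$-stable and no kernel containing $f$ is $G$-stable.

\medskip\noindent
\textbf{Theorem B.} (Linearization, Section \ref{SB})

\noindent
Every finite abelian subgroup of $\Aut_k(B)$ without elements of order four is linearizable. In particular, so is every involution and every automorphism of odd order.

\medskip
The hypotheses of Theorem B are used only in Section \ref{SB}. For orders divisible by four we claim nothing beyond Theorem A.

Our starting point is the method by which Gupta and Pal \cite{GP} study Pham-Brieskorn rings, which goes back to Makar-Limanov: an exponential map survives in an associated graded ring, where rigidity may forbid it. We apply it to $B$ itself. In Section \ref{chain} we join the usual degree to a $G$-invariant degree function, in the manner of the Sarkisov program \cite{HM}. Since every variable lies in a kernel, graded rings of rigid Pham-Brieskorn type cannot occur on the way. In Section \ref{toric} we simplify the remaining ones by a descent modelled on the Markov equation \cite{HP}; related numerics appear in \cite{DR}. Section \ref{SA} uses the local slice constructions of Freudenburg and Daigle \cite{Fr,D2}, and chains of dilatations as in Sathaye's work \cite{Sa}. Section \ref{app} contains two applications.

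\section{Preliminaries}

\subsection{Kernels and Danielewski surfaces}

The next theorem combines results of Miyanishi \cite{Mi}, Daigle \cite{D1} and Daigle and Kaliman \cite{DK}.

\begin{thm}\label{ker}
Every kernel $A$ of $B$ is a polynomial ring $k[f,g]$. The derivation $\partial$ defined by $df\wedge dg\wedge db=\partial(b)\,\Omega$ is irreducible and locally nilpotent, with kernel $A$. The ideal $A\cap\partial B$ of $A$ is principal.
\end{thm}

A generator of this ideal is called the {\it plinth} of $A$.

Let $K$ be a field of characteristic zero, and consider a surface $K[g,h,r]/(gh-P(r))$ with $P$ monic of degree $n\geq1$. We call $n$ its {\it degree}. A {\it frame} is a triple of generators satisfying such a relation. The {\it swap} exchanges $g$ and $h$. The {\it shear} by $\phi\in K[T]$ keeps $g$ and $P$, and replaces $r$ by $r+g\phi(g)$. A {\it vertex} is a kernel of the surface, and an {\it edge} is a pair $\{K[g],K[h]\}$ coming from a frame. For the following facts see \cite{D2,BD}; the case $n=1$ is due to Jung, van der Kulk and Rentschler.

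\begin{thm}\label{graph}
All vertices and edges come from frames obtained from a given one by shears and swaps. Call the maximal complete subgraphs blocks. The incidence graph of vertices and blocks is a tree. The block of a frame consists of
\begin{enumerate}[\rm(i)]
\item its edge, if $n\geq3$;
\item the isotropic lines of $Kg+Kh+Kr$, if $n=2$ and $P-r^2\in K$;
\item the lines of $(K+Kg+Kh)/K$, if $n=1$.
\end{enumerate}
For $n\geq2$, an edge determines $g,h$ up to order and scalars, and $r$ up to an affine substitution.
\end{thm}

If $f$ is basic, we write $K=k(f)$ and $B_K=B\otimes_{k[f]}K$. Since $B_K^*=K^*$, all the polynomials $f-c$, $c\in k$, are prime.

\subsection{Degree functions and homogenization}

A {\it degree function} will mean a function $\delta=-c\ord_E$ which is non-negative on $B\setminus\{0\}$, where $c\in\Q_{>0}$ and $E$ is a prime divisor on a normal model of $\Frac B$. Put
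$$\delta(\Omega)=-c(\ord_E\Omega+1),\qquad B_\delta=\{b\in B\mid\delta(b)\leq0\}.$$
The ring $B_\delta$ is factorially closed in $B$. If its transcendence degree is one, it has the form $k[f]$. We call $\delta$ {\it positive} if $B_\delta=k$.

We use the homogenization theorem of Derksen, Hadas and Makar-Limanov \cite[Theorem 2.6]{Cr}. If $\delta$ is positive and $\gr_\delta B$ is finitely generated, then the leading forms of the elements of a kernel of $B$ lie in a graded kernel of $\gr_\delta B$. This may be repeated for a second grading.

A positive $\delta$ is {\it toric} if $C=\gr_\delta B$ is a normal semigroup ring $k[\sigma\cap M]$, with $M\cong\Z^3$, graded by a linear form $w$ on $M$. We identify monomials with their exponents. A {\it presentation} of $\delta$ consists of lifts to $B$ of monomial generators of $C$, together with relations
$$F=F_0+\sum_mF_m$$
among these lifts. Here $F_0$ runs through a finite $M$-homogeneous Gr\"obner basis of the ideal of $C$, the exponent of $F_m$ is that of $F_0$ minus $m$, and $w(m)>0$. The vectors $m$ which occur are the {\it drops}.

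A non-zero rational linear form $w'$ is {\it admissible} if it is non-negative on $\sigma$ and on the drops. By the division algorithm, giving the lifts their $w'$-weights defines a filtration of $B$ whose graded ring has the relations $F_0+\sum_{w'(m)=0}F_m$. This ring is a flat deformation of $C$, so it is a normal domain. We obtain a degree function $\delta_{w'}$, which we call {\it adjacent} to $\delta$.

\begin{rem}\label{lex}
{\em Let $\delta'$ be the first component of minus a valuation with lexicographically ordered values. Suppose that the latter function is positive on $B\setminus k$, with graded ring $k[\sigma\cap M]$ as above. Lifting generators and relations gives lexicographically positive drops. A linear form which is positive on these and on $\sigma\setminus\{0\}$ defines a toric degree function, and $\delta'$ is adjacent to it.}
\end{rem}

\subsection{Some known results}

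We need the Epimorphism Theorem \cite{AM} in the following form.

\begin{thm}\label{AMS}
If $k[y,z]/(P)=k^{[1]}$, then $P$ is a variable. In particular, if a weighted leading form of $P$ is $(y^a-z^b)^e$, then $a=1$ or $b=1$.
\end{thm}

The next statement is the log minimal model program for threefolds, with abundance \cite{KMM} and finiteness of models \cite{CS}.

\begin{thm}\label{MMP}
Let $D$ be a simple normal crossing divisor on a smooth projective threefold $Y$, and let $H_0,\dots,H_l$ be semiample. The set of $(\lambda_i)\in[0,c]^{l+1}$, $c\in\Q_{>0}$, for which $K_Y+D+\sum\lambda_iH_i$ is pseudo-effective is a rational polytope. At its rational points there is a good minimal model. It has a finite rational polyhedral decomposition on whose open cells the log canonical model is constant.
\end{thm}

Finally we use the higher rank finite generation theorem of Xu and Zhuang; see \cite[Section 4]{XZ}, \cite[Chapter 5]{Xu} and \cite{Ch}.

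\begin{thm}\label{XZ}
Let $(W,E_1+\dots+E_l)$ be a projective dlt pair, let $L$ be a sufficiently divisible multiple of $-(K_W+\sum E_i)$, and suppose that $L$ is ample. Then $\bigcap E_i$ is non-empty and irreducible. The multigraded ring associated with the filtrations of $\bigoplus_nH^0(W,nL)$ by $\ord_{E_1},\dots,\ord_{E_l}$ is a finitely generated normal domain of klt type. It maps isomorphically onto the graded ring of each monomial valuation with positive weights on the $E_i$. The same holds for any subset of the $E_i$.
\end{thm}

\section{A Chain of Degree Functions}\label{chain}

We first record how the topology of $\A^3$ restricts its graded rings.

\begin{lem}\label{top}
Let $\delta$ be positive, and let $C=\gr_\delta B$ be finitely generated, normal and of klt type. Let $U$ be the complement of the origin in $\Spec C$. Then $C$ is Gorenstein, with canonical generator of degree $\delta(\Omega)$. Moreover $H^2(U,\Z/n)=0$ for all $n$, $\Pic U=0$, and $\Cl C$ is finite.
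\end{lem}

\begin{proof}
Take the value group to be $\Z$, and consider the {\it Rees family} $\Spec\bigoplus_j\{\delta\leq j\}t^j\to\A^1$. Its total space is Cohen-Macaulay, and $t^{\delta(\Omega)}\Omega\wedge dt$ has trivial divisor. Adjunction gives the first assertion.

Thus $U$ is smooth outside finitely many $k^*$-orbits, along which it has Du Val singularities. So all Milnor fibres of $t$ at points of $U$ are connected and simply connected. Intersect the family with a weighted unit sphere in the generators of $C$. We get a proper family whose special fibre is a deformation retract of $U$. Its nearby fibre is the link at infinity of $\A^3$, a homology $5$-sphere. The spectral sequence of nearby cycles embeds $H^2(U,\Z/n)$ in the second cohomology of this link, which is zero.

By the Kummer sequence $\Pic U$ is divisible. It is finitely generated, because $C$ is a klt cone, so it vanishes. As $U$ is $\Q$-factorial, $\Cl C$ is finite.
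\end{proof}

\begin{cor}\label{cox}
If $\delta$ is toric, then $\gr_\delta B=k[z_1,z_2,z_3]^\mu$, where $\mu\subset SL_3$ is a finite diagonal group. It is the product of the stabilizers of the three axes, whose orders $p_1,p_2,p_3$ are pairwise coprime.
\end{cor}

\begin{proof}
The cone $\sigma$ is simplicial because $\Cl C$ is finite, and $\mu\subset SL_3$ because $C$ is Gorenstein. Since $\Pic U=0$, the stabilizers generate $\mu$. Suppose that a prime $d$ divides two of the $p_i$. Then $\mu$ contains all diagonal elements of order $d$ in $SL_3$, so $d$ divides the third. The Leray sequence of $[(\A^3\setminus0)/\mu]\to U$ contains
$$\operatorname{Hom}(\mu,\Z/d)\to(\Z/d)^3\to H^2(U,\Z/d)=0.$$
This is impossible, since $\mu$ has rank at most two.
\end{proof}

\begin{lem}\label{dan}
Suppose that $B_\delta=k[f]$, and that $\gr_\delta B_K$ is $K[g,h,r]/(gh-r^n)$ with $g,h,r$ homogeneous. Then $f$ is basic of degree $n$.
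\end{lem}

\begin{proof}
Lift the generators, with $\delta(g)\leq\delta(h)$. Their relation has the form $gh=P(r)+g\phi(g,r)+h\psi(r)$. Replace $g$ by $g-\psi(r)$, and then absorb the remaining multiples of $g$ into $gh$.
\end{proof}

Let $Y$ be a smooth projective compactification of $\A^3$ with simple normal crossing boundary $D$. Let $H$ be a big and semiample effective $\Q$-divisor supported on $D$. Let $\tau=\tau(H)$ be the least number for which $L=K_Y+D+\tau H$ is pseudo-effective. It is positive, since $K_Y+D$ is negative on general lines.

Call $\beta\in B\setminus\{0\}$ a {\it section} if
$$Z_\beta=\operatorname{div}(\beta\,\Omega^{\otimes m})+m(D+\tau H)\geq0$$
for some $m>0$. By Theorem \ref{MMP}, $\tau$ is rational and sections exist. For $\delta=-c\ord_E$ put $\delta(H)=c\ord_EH$. Pulling back $Z_\beta$ gives
\begin{equation}\label{ineq}
\delta(\beta)+m\,\delta(\Omega)\leq m\tau\,\delta(H).
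\end{equation}
Equality holds exactly when $\ord_E$ is monomial on $(Y,D)$ and its centre does not lie in $Z_\beta$. Hence $\delta(\Omega)\leq\tau\delta(H)$ for every degree function. Let $\mathcal M(H)$ be the set of those for which $\delta(\Omega)=\tau\delta(H)$.

\begin{lem}\label{MH}
Let $H$ be ample with support $D$.
\begin{enumerate}[\rm(i)]
\item $\mathcal M(H)$ is non-empty. It is the set of non-zero rational points of a convex rational cone of monomial valuations on $(Y,D)$, taken with the opposite sign.
\item For $\delta\in\mathcal M(H)$, the algebra $\gr_\delta(B\otimes_{B_\delta}\Frac B_\delta)$ is finitely generated over $\Frac B_\delta$, normal and of klt type.
\item If $\delta$ lies strictly between $\delta',\delta''\in\mathcal M(H)$, then $B_\delta=B_{\delta'}\cap B_{\delta''}$, and the algebra in {\rm(ii)} is the bigraded algebra of the two filtrations $\delta',\delta''$.
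\end{enumerate}
\end{lem}

\begin{proof}
Let $Y'$ be the log canonical model for $L+\epsilon H$, with $\epsilon>0$ small. It maps to $Z=\operatorname{Proj}\bigoplus H^0(mL)$, and the transform of $L$ is pulled back from $Z$. Let $W$ be the generic fibre, and $E=\sum_{i=1}^lE_i$ the trace of $D$ on it. Since $L$ is not big, $\dim W\geq1$. The divisor $-(K_W+E)\sim_\Q\tau H_W$ is ample, and $H_W$ has support $E$.

The pair $(W,E)$ stays log canonical when we add a small multiple of the transform of a general member of $|mH|$. So that transform contains no log canonical centre, and $Y'\dashrightarrow Y$ is defined at the generic points of these centres. This map contracts no divisor and $Y$ is smooth, so it is a local isomorphism there. Thus $(W,E)$ is dlt. Each $E_i$ is normal and any two geometric components of $E$ meet, so each $E_i$ is geometrically irreducible. Hence Theorem \ref{XZ} applies over $k(Z)$.

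As $B$ is factorial, $B'=\mathcal O(W\setminus E)$ is obtained from $B$ by inverting the primes which are contracted on $Y'$ or vertical over $Z$. These are exactly the prime factors of sections. Indeed, sections do not vanish on $W$; vertical divisors lie in pull-backs from $Z$; and $Y\dashrightarrow Y'$ is an isomorphism outside the stable base locus of $L$, because $H$ is ample.

If $\delta\in\mathcal M(H)$, then equality holds in (\ref{ineq}) and $\delta(\beta)=0$ for every section. So $-\delta$ is trivial on $k(Z)$ and monomial on $(W,E)$, and $\delta\geq0$ on $B'$. The converse also follows from (\ref{ineq}), since sections are units of $B'$.

Now localize the ring of Theorem \ref{XZ} at a section whose divisor is a multiple of $H_W$, and take the part of degree zero. We find that $B'$ is a union of subspaces with the following property. Each has a basis $b_j$ such that $\delta(b_j)$ is linear on the cone of monomial valuations, and $\delta(\sum c_jb_j)=\max_{c_j\neq0}\delta(b_j)$. (The theorem gives this in the interior of the cone, and continuity extends it to the boundary.) The vectors of pole orders of the $b_j$ form a finitely generated semigroup in $\Z^l$. None has all entries negative, because a function on $W$ without poles is constant. By Farkas' lemma, some non-zero vector in $\Q_{\geq0}^l$ is non-negative on this semigroup. This proves (i). Assertions (ii) and (iii) follow by further localization.
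\end{proof}

\begin{prop}\label{path}
Let $G\subset\Aut_k(B)$ be finite. There are degree functions $\delta_0,\dots,\delta_l$ such that $\delta_0$ is the usual degree, $\delta_l$ is $G$-invariant, and each $B_{\delta_i}$ is $k$, a ring $k[f]$, or a kernel. Moreover, for each $i<l$, either
\begin{enumerate}[\rm(i)]
\item $\delta_i$ and $\delta_{i+1}$ are adjacent to a common toric degree function, or
\item $B_{\delta_i}\cap B_{\delta_{i+1}}$ contains a basic polynomial.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y$ be an equivariant log resolution of the closure of $\A^3$ in $\prod_{\gamma\in G}\Pj^3$. Let $H_0$ be the pull-back of the plane at infinity, and $H_1=\sum_\gamma\gamma H_0$. Let $H_2$ be a $G$-invariant effective ample divisor with support $D$. Put
$$H_{\lambda,\epsilon}=(1-\lambda)H_0+\lambda H_1+\epsilon H_2\qquad(0\leq\lambda,\epsilon\leq1).$$
By Theorem \ref{MMP}, $1/\tau(H_{\lambda,\epsilon})$ is affine on the cells of a finite rational subdivision of the square. When $\delta(\Omega)>0$, it is bounded above by the affine function $\delta(H_{\lambda,\epsilon})/\delta(\Omega)$. So if $\delta\in\mathcal M(H_{\lambda,\epsilon})$ at an interior point of a cell, the same holds at all rational points of the closed cell.

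Fix a rational $\epsilon>0$ so small that every closed cell meeting the line at height $\epsilon$ reaches height $0$. Travel along this line, and choose an element of $\mathcal M$ in each successive cell. At $\lambda=0$ we get the usual degree up to a scalar, since $\mathcal M(H_{0,\epsilon})\subset\mathcal M(H_0)$, and the plane at infinity is the only log canonical place of $(\Pj^3,\Pj^2)$. At $\lambda=1$ we may choose a $G$-invariant element, by convexity. If $B_{\delta_i}$ has transcendence degree two, then the algebra in Lemma \ref{MH}(ii) is a polynomial ring in one variable, so $B_{\delta_i}$ is a kernel.

Discard repetitions up to scalars. Two consecutive terms $\delta',\delta''$ then span a segment in some $\mathcal M(H_{\lambda,\epsilon})\subset\mathcal M(H_{\lambda',0})$. Let $\delta$ be an interior point, and $C$ the bigraded algebra of Lemma \ref{MH}(iii).

\smallskip\noindent
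{\bf Case I:} $\delta$ is not positive. Then $B_\delta=k[f]$, since a degree function trivial on a kernel is unique up to scalars. So $C$ is a normal surface over $K$ with a grading of rank two, that is, a toric surface. It is Gorenstein by the first step of Lemma \ref{top}, applied to $\Omega/df$. Hence it is $gh=r^n$, and Lemma \ref{dan} gives (ii).

\smallskip\noindent
{\bf Case II:} $\delta$ is positive. Let $R$ be the bidegree of the canonical generator of $C$. Each $\delta(\gamma H_0)$ is the largest of the degrees of three variables, and $\delta(\Omega)=\tau\delta(H_{\lambda',0})$ along the segment. Every variable lies in a kernel. So homogenization gives:
\begin{itemize}
\item[$(*)$] $R$ is a non-negative combination of bidegrees of elements of bigraded kernels of $C$.
\end{itemize}

A two-dimensional torus acts on the klt cone $\Spec C$, with rational quotient $\Pj^1$. An invariant prime divisor either lies over a point of $\Pj^1$, with a multiplicity, or is horizontal. Since $\Cl C$ is finite, there are two possibilities. Either there is one horizontal divisor and all fibres are irreducible; or there is none, one fibre has two components, and the others are irreducible. By \cite{HS,HW}, $C$ is the ring of invariants of a finite diagonal group in its Cox ring. The latter is generated by the equations of the invariant divisors, subject to the linear relations between the equations of the fibres. If at most two fibres are multiple or reducible, $C$ is toric. Assume that at least three are.

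Consider a bigraded kernel, and invert its non-zero homogeneous elements. If its bidegrees have rank one, $C$ becomes $k(\Pj^1)[\chi^{\pm1}][s]$. Then $s=0$ is a horizontal divisor, on which no homogeneous element of the kernel vanishes. If they have rank two, $C$ becomes $k[\chi_1^{\pm1},\chi_2^{\pm1}][s]$. This open set contains a divisor over every point of $\Pj^1$ but one, and only $s=0$ can be multiple.

Suppose there is a horizontal divisor. With three multiple irreducible fibres, only rank one can occur. The order along the horizontal divisor is a linear function of the bidegree, with value $1$ on $R$. This contradicts $(*)$.

So only rank two occurs. It follows that there are exactly two multiple irreducible fibres, and that the reducible fibre has a reduced component. The Cox ring is therefore $u^jv=x^a+y^b$, and $R$ is the bidegree of $xyu^{1-j}$. If $j\geq2$, the open set above contains the general point of $v=0$, so homogeneous kernel elements are monomials in $u,x,y$. The bidegrees of $x$ and $y$ are proportional to each other and independent of that of $u$, so $(*)$ fails. Hence $j=1$, and filtering by $\ord_y$ degenerates $C$ to a normal toric ring.

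In either case, lift the generators and relations of the toric ring within the bifiltration. Then $\delta'$ and $\delta''$ are both non-negative on the drops, which gives (i).
\end{proof}

\section{Some Auxiliary Results on Toric Degree Functions}\label{toric}

Let $\delta$ be toric, with $C=\gr_\delta B$ as in Corollary \ref{cox}. Put
$$N=p_1p_2p_3,\qquad R=z_1z_2z_3,\qquad f_i=z_i^{N/p_i}.$$
A linear form $w'$ is given by the weights $w'_i$ of the $z_i$. We write $|w'|=\sum w'_i$, and $\mathbf e_i$ for the unit vectors. For positive admissible $w'$, we have $\delta_{w'}(\Omega)=|w'|$ by Lemma \ref{top}.

\subsection{Types and mutations}

Suppose that a graded ring as in Lemma \ref{top} has a curve of $A_{p-1}$ singularities; we call $p$ its {\it order}. Transversally, the Rees family is $uv=\prod_j(y-\xi_j(t))$. The numbers $\ord_t(\xi_j-\xi_{j'})$, measured in the units of the degree function, are the {\it depths} of the curve. They are intrinsic, being the orders of the periods on the vanishing spheres.

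Let $p=p_1\geq2$, and put $u=z_2^p$, $v=z_3^p$, $y=z_2z_3$. Then $\Spec C$ is the quotient of $\{uv=y^p\}\times\A^1$ by a group $\mu'$ of order $N/p$. A presentation gives a flat torus-equivariant deformation $F_0+\sum t^mF_m$ over the semigroup ring generated by the drops. By equivariant versality, along the first axis it is formally given by
\begin{equation}\label{local}
uv=y^p\Bigl(1+\sum_{2\leq j\leq p}\ \sum_lc_{jl}\,t^{jR-lf_1}f_1^l/R^j\Bigr).
\end{equation}
The polynomial $R^p+\sum c_{jl}f_1^lR^{p-j}$ over $k((1/f_1))$ has distinct roots, because $\A^3$ is smooth. Let $S_1$ be the set of numbers $p\deg_{f_1}(\xi-\xi')$, for distinct roots $\xi,\xi'$, and put $s_1=\max S_1$.

For a positive admissible $w'$, specialize $t^m$ to $t_0^{w(m)}t^{w'(m)}$. The differences of the roots of (\ref{local}) then have the $t$-orders
\begin{equation}\label{depth}
|w'|-s\,w'(f_1)/p\qquad(s\in S_1).
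\end{equation}
So these numbers are non-negative. The positive ones are the depths of those singular curves of $\gr_{\delta_{w'}}B$ which specialize to the first axis. Taking $w'=w$, we see that $S_1$ depends only on $\delta$.

Define $S_2,S_3$ likewise, with $S_i=\varnothing$ when $p_i=1$. The unordered triple of pairs $(p_i,S_i)$ is the {\it type} of $\delta$. Let $\Pi$ be the cone of all $w'\geq0$ for which the numbers (\ref{depth}) are non-negative on all three axes. It contains $w$ in its interior.

\begin{lem}\label{ext}
\begin{enumerate}[\rm(i)]
\item Any presentation can be modified so that all non-zero rational $w'\in\Pi$ are admissible, without changing the functions $\delta_{w'}$ already defined.
\item Let a finite group $G$ preserve $\delta$ and the grading of $C$ by some $w'\in\Pi$. Then for a suitable presentation $w'$ is admissible and $\delta_{w'}$ is $G$-invariant.
\end{enumerate}
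\end{lem}

\begin{proof}
We have $H^1(U,T_U)=H^1(\A^3\setminus0,T)^\mu=0$. As $C$ is normal, a first order deformation of $C$ which is trivial along the axes is therefore trivial.

(i) Among the drops which are negative somewhere on $\Pi$, choose $m$ with $w(m)$ least. It is not a sum of two or more drops, so $(F_m)$ is a first order deformation of $C$. Along the first axis it is trivial unless $m=jR-lf_1$ with $c_{jl}\neq0$. In that case $l/j\leq s_1/p$, because the roots have sum zero, and $m$ would be non-negative on $\Pi$. The same holds for the other axes, so the deformation is trivial.

Hence we can remove $m$ by adding to the lifts and to the relations terms whose exponents are lower by $m$. The new drops are sums of old ones and have larger $w$-value. Only finitely many drops are possible, so the process ends. It does not change $\delta_{w'}$ for previously admissible $w'$.

(ii) Take equivariant lifts of spaces of generators and relations which are stable under both $G$ and the torus. Argue as in (i) with the drops on which $w'$ is negative, treating together all those with the same value of $(w,w')$. Each correction can be averaged over $G$.
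\end{proof}

From now on presentations are taken as in (i). For $w'$ interior to $\Pi$, the function $\delta_{w'}$ is toric, of the same type as $\delta$.

\begin{lem}\label{wall}
Let $p=p_1\geq2$ and $s=s_1$. Let $a$ be the denominator of $s/p$, and put $p^*=sN/p-p$.
\begin{enumerate}[\rm(i)]
\item $s$ is a positive integer. We have $p=ae$ and $p^*=be$ with integers $a\geq2$, $b,e\geq1$ and $\gcd(a,b)=1$. The inequalities {\rm(\ref{depth})} amount to $w'_1\leq\omega_1|w'|$, where
$$\omega_1=p^2/(sN)=a/(a+b).$$
\item Call the corresponding facet of $\Pi$ the first wall. For $w'$ in its relative interior,
$$\gr_{\delta_{w'}}B\cong\bigl(k[u,v,y,z_1]/(uv-(y^a-z_1^b)^e)\bigr)^{\mu'}.$$
For any positive $w'$ on the wall, this is the local equation along the first axis.
\item For every $w'$ on the wall, $\delta_{w'}$ is adjacent to a toric function whose type is obtained by replacing $(p,S_1)$ with $(p^*,S_1)$ if $b\geq2$, and with $(p^*,S_1\setminus\{s\})$ if $b=1$.
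\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\mathbf e_1\in\Pi$, and let $A$ be the degree zero ring of $\delta_{\mathbf e_1}$. The graded pieces of this function have rank one over $A$. So $A$ is a kernel, and $A=k^{[2]}$. But $\gr_\delta A=k[z_2,z_3]^\mu$ is a cyclic quotient singularity of order $p$, so $\Spec A$ is not simply connected at infinity. Hence $\mathbf e_1\notin\Pi$. On increasing $w_1$ we therefore meet the first wall, and no other, at a positive weight.

For $w'$ in the relative interior of this wall, the surviving drops are multiples of the exponent of $y^a/z_1^b$, where $b=ap^*/p$ is a positive integer. By the first paragraph of the proof of Lemma \ref{ext}, all first order deformations with these exponents are realized in the family $uv=P_0(y,z_1)$ modulo $\mu'$. Here $P_0$ is weighted homogeneous, monic of degree $p$ in $y$, and has no term in $y^{p-1}$. So this family is versal for such deformations, and our ring is a member of it.

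We have $P_0\neq y^p$, since one of the numbers (\ref{depth}) vanishes. If $P_0$ had two distinct factors among $y$ and the $y^a-\lambda z_1^b$, the components of $u=0$ would give a divisor class of infinite order. So, after rescaling, $P_0=(y^a-z_1^b)^e$. As $y^{p-1}$ is absent, $a\geq2$. Since $p$ is prime to $N/p$, we get $\gcd(a,b)=1$. The terms of (\ref{local}) which survive are the same for all positive weights on the wall. This proves (i) and (ii).

Filter the ring in (ii) by the order along $y=0$. We get the toric ring $uv=z_1^{be}$ modulo $\mu'$. Apply Remark \ref{lex} to $\delta_{w'}$, refined first by a general weight on the wall and then by this filtration. To find the new type, compare (\ref{depth}) for the two toric functions at a weight in the relative interior of the wall. The second and third axes keep their orders, depths and the degrees of their generators. The number $w'(f_1)/p$ is unchanged, because $y^a$ and $z_1^b$ have equal degree. Finally, the value zero occurs in (\ref{depth}) for the new function exactly when $b\geq2$.
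\end{proof}

The change of type in (iii) is the {\it mutation} at the index $1$. The index is {\it descending} if $\omega_1>1/2$, that is, if $N$ decreases. Otherwise $\omega_1<1/2$, and the mutation is reversed by a descending one. For two singular axes we have
\begin{equation}\label{prod}
\omega_1\omega_2=1/(s_1s_2p_3^2).
\end{equation}
Call a type, or a toric function of that type, {\it good} if descending mutations lead from it to $N=1$.

\begin{lem}\label{good}
A good type with $N>1$ has exactly one descending index. Consequently a type is good if and only if any given mutation of it is good.
\end{lem}

\begin{proof}
By (\ref{prod}) it is enough to show that $s_is_jp_l^2\geq4$ whenever $\{i,j,l\}=\{1,2,3\}$ and $p_i,p_j\geq2$. We use induction on $N$. Only the case $p_l=1$ needs proof. Then a descending mutation to a good type takes place at $i$ or $j$, say at $i$.

If $p_i^*\geq2$, the induction hypothesis applies, since the mutation does not increase $s_i$. If $p_i^*=1$, then $s_ip_j=p_i+1\geq3$. Also $s_j\geq p_j+1$, by Lemma \ref{wall}(i) for the mutated type. Hence $s_is_j\geq s_ip_j+s_i\geq4$.
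\end{proof}

\subsection{Descent with a group action}

\begin{prop}\label{vertex}
Let a positive degree function $\delta$ be adjacent to a good toric function $\delta'$.
\begin{enumerate}[\rm(i)]
\item Every toric function $\delta''$ to which $\delta$ is adjacent is good.
\item If a finite group $G$ preserves $\delta$, then it preserves a good toric function whose number $N$ is at most that of $\delta'$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $C_\delta=\gr_\delta B$. By Lemmas \ref{wall}(iii) and \ref{good}, we may assume that, for both $\delta'$ and $\delta''$, the weight $w$ defining $\delta$ lies on no descending wall. It lies on at most two walls, since $\Pi$ has non-empty interior. Call an axis {\it free} if $w$ does not lie on a wall belonging to it.

Consider one of the two toric functions, and suppose that its third axis is free. Put $\rho=(1,1,0)$. As $\omega_i<1/2$ for the walls through $w$, the weight $w-\epsilon\rho$ is interior to $\Pi$ for small $\epsilon>0$. So $\rho$ defines a valuation of $C_\delta$ whose graded ring is the toric ring. Its centre is a curve $O_3$ with coordinate ring $k[f_3]$. Transversally to $O_3$ we have an $A_{p_3-1}$ singularity, which is smooth if $p_3=1$, and $\rho$ is the order of vanishing on its smooth local cover. Thus $O_3$ alone determines $\rho$. It also determines $\delta_{w-\epsilon\rho}$ for small $\epsilon$, since comparing two finite sets of lifts involves finitely many inequalities. We call $O_3$ the curve of the free axis.

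If $\delta'$ has $N=1$, then $C_\delta$ is a polynomial ring, and (ii) holds with $\delta$ itself. Otherwise let $O$ be the curve of the axis $i$ which is descending for $\delta'$. It is the only singular curve of $C_\delta$ of order $p_i$, since the orders of the others divide the other $p_j$. So $G$ preserves $O$, and (ii) follows.

For (i), the types agree if $w$ lies on no wall for either function. They also agree if $\delta'$ and $\delta''$ have free axes with the same curve. We distinguish cases by the number of walls of $\delta''$ through $w$.

\smallskip\noindent
{\bf Case I:} no wall. If $\delta'$ has $N=1$, we are done. Otherwise the singular curve $O$ is an axis of $\delta''$.

\smallskip\noindent
{\bf Case II:} one wall. Then $C_\delta$ is the quotient of $u'v'=y^a-z^b$, with $2\leq a<b$, by a finite diagonal group which preserves $yz$ and acts freely in codimension one. It is singular, so $O$ exists. If $O$ is not the curve of a free axis of $\delta''$, it is $u'=v'=0$. The graded ring of its valuation is then the ring of invariants of $(k[y,z]/(y^a-z^b))[u',v']$. This is not normal, because the group acts freely at a general point of $y=z=0$. But it is the toric ring of $\delta'$, a contradiction.

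\smallskip\noindent
{\bf Case III:} the walls $1$ and $2$. By (\ref{prod}), $\omega_1\omega_2\leq1/5$. Since both factors are less than $1/2$, we get $\omega_1+\omega_2<9/10$. If $(p_1,p_2)=(2,3)$, then $\omega_1\leq1/3$ and the sum is less than $5/6$. In all other cases, up to symmetry, $p_1p_2\geq10$. Therefore
$$n:=w(f_3)=p_1p_2(1-\omega_1-\omega_2)|w|>|w|=\delta(\Omega).$$
Take the value group to be $\Z$. The $n$-th roots of unity act on $\Spec C_\delta$ through the grading, and they fix $O_3$ pointwise. We follow their fixed locus under the two toric degenerations.

On the toric fibre $R$ vanishes on this locus, so the locus is a union of axes and coordinate planes. Near a non-free axis, of order $p$, use the local equation of Lemma \ref{wall}(ii). A fixed point of the general fibre has $y=0$, and so $uv\neq0$. Then the whole surface $y=0$ is fixed, and it specializes to both planes through the axis. Moreover $n$ divides $p\,\delta(\Omega)$, which is the degree of $z_1^puv$.

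Suppose that $O_3$ lies in a fixed surface. Under the degeneration given by $\delta''$, the limit of this surface contains a plane, hence a non-free axis. So it contains the plane $z_3=0$, and hence both non-free axes. Then $n$ divides $p_1\delta(\Omega)$ and $p_2\delta(\Omega)$, which is impossible. Thus $O_3$ is a component of the fixed locus.

Under the degeneration given by $\delta'$, it therefore does not specialize to a non-free axis. Away from those axes and the origin, the degeneration is equivariantly locally trivial. So $O_3$ specializes to a free axis of $\delta'$, and it is the curve of that axis.
\end{proof}

\begin{prop}\label{pos}
If a finite group $G$ preserves a positive degree function adjacent to a good toric one, then $G$ is linearizable.
\end{prop}

\begin{proof}
By Proposition \ref{vertex}(ii), $G$ preserves a good toric function $\delta$. Choose one with $N$ least. The group lifts to a finite group of graded automorphisms of $k[z_1,z_2,z_3]$ normalizing $\mu$, and we may choose the $z_i$ so that it acts linearly.

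Suppose $N>1$, and let $i$ be the descending index. The stabilizer of the $i$-th axis is characteristic in $\mu$. So the lifted group preserves both $kz_i$ and the span of the other two variables. Hence $G$ preserves the grading by the point $w'=w+\lambda\mathbf e_i$ of the $i$-th wall. By Lemma \ref{ext}(ii) it preserves $\delta_{w'}$. Now Lemma \ref{wall}(iii) and Proposition \ref{vertex}(ii) contradict the minimality of $N$.

So $\gr_\delta B=k[z_1,z_2,z_3]$. An equivariant lift of the span of the $z_i$ gives the required variables.
\end{proof}

\section{Theorem A: Invariant Fibrations}\label{SA}

\subsection{Models of a basic polynomial}

We say that a toric function $\delta$ {\it borders} $f$ if some adjacent function $\delta_{w'}$ has degree zero ring $k[f]$. Then exactly one entry of $w'$ vanishes, say $w'_1$, and we may take $f$ to be the lift of $f_1$.

\begin{lem}\label{border}
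\begin{enumerate}[\rm(i)]
\item If a non-positive $\delta'$ is adjacent to $\delta$, then $\delta$ borders some $f\in B_{\delta'}$.
\item If $\delta$ borders $f$ as above, then $\Pi\cap\{w'_1=0\}$ is two-dimensional, and $f$ is basic of degree $p_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $\delta'=\delta_{\mathbf e_3}$, then $p_3=1$ by Lemma \ref{wall}(i), and we use the weight $(0,\epsilon,1)$. The other case holds by definition.

(ii) If the intersection were a ray, we would have $\omega_2+\omega_3=1$. By (\ref{prod}) and Lemma \ref{wall}(i), $ab/(a+b)^2$ would be the reciprocal of an integer for some coprime $a\geq2$ and $b$. This is false. For $w'$ inside this facet, the surviving drops are multiples of $f_1$. So the graded ring of $B_K$ has one-dimensional pieces indexed by the monomials in $z_2^{p_1},z_3^{p_1},z_2z_3$. Apply Lemma \ref{dan}.
\end{proof}

If the index $2$ or $3$ is descending, its wall meets this facet, so the mutation can be chosen to border $f$. After finitely many such steps neither index is descending. We then call $\delta$ {\it reduced}.

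\begin{lem}\label{red}
Let $\delta$ be reduced and border $f$, and put $n=p_1$. After translating $f$, there is a frame $(g,h,r)$ of $B_K$ in $B$, with $P\in k[f][r]$, such that one of the following holds.
\begin{enumerate}[\rm(a)]
\item $B=k[f,g,h,r]$, and the plane curve $P=0$ is an affine line.
\item $n\geq2$ and $fg\,\Omega=df\wedge dg\wedge dr$. The fibre $f=0$ maps to a curve $\Gamma$ in the surface $gh=P|_{f=0}$. At each pole of $g$ on $\Gamma$, its pole order is at least two, and the generator of every other vertex of that surface has a larger pole order.
\end{enumerate}
The type of $\delta$ is determined by the subring $\mathcal B=k[f,g,h,r]$ of $B$.
\end{lem}

\begin{proof}
If $p_2,p_3\geq2$, then $\omega_2+\omega_3>1$ and one of these indices is descending. So we may assume $p_3=1$. Put $q=p_2$.

Suppose $q=1$. Then $B$ is generated by lifts of $f_1,u,v,y$. Since $\mathbf e_2,\mathbf e_3\in\Pi$, each lower term in the relation $uv=y^n+\cdots$ is a power of $f$ times $u$, $v$ or some $y^j$ with $j<n$. Translating $u$ and $v$ gives $gh=P$. The curve $P=0$ is smooth and irreducible, because $B$ is regular and factorial. It has the Euler characteristic of $\A^3$, so it is a line. This is (a).

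If $n=1<q$, the same argument applies with the first two axes exchanged. Theorem \ref{AMS} then gives $b=1$ on the second wall, so $\delta$ is not reduced.

Now let $n,q\geq2$. The degree zero ring of $\delta_{\mathbf e_3}$ is a kernel $A=k[f,g]$, where $g$ lifts $f_2$. By Lemma \ref{border}, $g$ is basic of degree $q$. Let $r$ lift $R$. Then $\partial r\in A$ has degree $w'(f_1)+w'(f_2)$ for all $w'$ interior to $\Pi$. So it has bidegree $(1,1)$ in $f,g$. The map $\A^3\to\Spec A$ is a trivial $\A^1$-bundle off $\partial r=0$. Its general fibre has $n$ components over one curve and $q\neq n$ components over another. Hence $\partial r$ is reducible, and after translations and scaling $\partial r=fg$.

The $A$-modules $\mathcal F_j=\{\delta_{\mathbf e_3}\leq j\}$ have free successive quotients of rank one. Computing in $B_K$ gives $r\mathcal F_{n-1}\subset\mathcal F_{n-1}+g\mathcal F_n$. So $r$ is integral over $k[f]$ modulo $g$. This gives $P$, and $h=P(r)/g\in B$. In the same way $f$ divides a monic polynomial $Q\in k[g][r]$ of degree $q$, and $\Gamma$ is birational to $Q=0$.

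For $w'_2$ small, the relation $f\cdot(Q/f)=Q$ is the local equation along the second axis. So $S_2$ is computed from the roots of $Q$. By Lemma \ref{wall}, after subtracting their mean, these roots all have the non-integral degree $s_2/q$ in $g$. Hence each pole of $g$ on $\Gamma$ is ramified. Normalize the pole order there by $\deg g=q$. Then $\deg(r+\phi(g))\geq s_2$ for all $\phi$. So every neighbour of $k[g]$ has degree at least $ns_2-q=p_2^*>q$.

Let $g=g_0,g_1,g_2,\dots$ be a shortest path of vertices, with $g_jg_{j+1}=P(r_j)$. If $\deg g_j>\deg g_{j-1}>0$, then $\deg r_{j-1}<\deg g_j$. We have $r_j=r_{j-1}+g_j\phi(g_j)$, where $\phi$ is non-zero, and non-constant if $n=2$. Hence $\deg g_{j+1}\geq2\deg g_j$. This proves (b).

Finally, $\mathcal B$ determines which case holds, and it determines $dg\wedge dr/g$ up to a constant. By Theorem \ref{graph} it determines the differences of the roots of $P$ up to a constant, and so it determines $S_1$. In case (b) it also determines $\Gamma$ and the vertex $k[g]$ of least degree. So it determines $Q$ up to scalings and substitutions $r\mapsto r+\phi(g)$, and hence $(q,S_2)$.
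\end{proof}

Translate $r$ so that $P$ has no term in $r^{n-1}$. Fix $c\in k$, and put $t=f-c$, $O=k[f]_{(t)}$ and $B_O=B\otimes_{k[f]}O$. We define subrings $O[g,h,r]$ of $B_O$, called {\it models}. The frames of a model are those obtained from its defining frame by swaps, shears over $O$ and rescalings by units. Its {\it centre} is the closure of the image of $\Spec B/tB$ in its special fibre.

The model of level $0$ is $\mathcal B_O$. It equals $B_O$, except at $c=0$ in case (b), because otherwise $g,r$ are algebraically independent modulo $t$. No vertex of its special fibre is constant on its centre. If $(g,h,r)$ is a frame of a model of level $m$, and $g$ is not constant on the centre, then $O[g,t^nh,tr]$ is a model of level $m+1$.

\begin{lem}\label{models}
\begin{enumerate}[\rm(i)]
\item A model of positive level determines the preceding model. If $h$ is constant on the centre for one of its frames, then the preceding model is $O[g,h/t^n,r/t]$, after a translation of $h$ when $n=1$.
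\item Each edge of $B_K$ comes from a frame of a unique model on whose centre neither $g$ nor $h$ is constant.
\item The ring $\mathcal B$ depends only on $k[f]$. The special fibre of each model other than $B_O$ has a canonical vertex.
\item Let $A\ni f$ be a kernel. Then $A=k[f,g]$, with plinth in $k[f]$ if $n=1$, and in $g\,k[f]$ if $n\geq2$. In the second case every $r'\in B$ with $\partial r'\in A$ is integral over $k[f]$ modulo $g$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) In the defining frame the special fibre is $gh=r^n$, and the centre is the line $h=r=0$. The preceding model consists of the elements of $B_K$ which are regular along the exceptional divisor obtained by blowing up the generic point of the centre. This description is intrinsic. For $n\geq2$ the centre contains the singular point. So in any frame, if $h$ is constant on the centre, then it is zero there. The centre is then again $h=r=0$, and the description applies.

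(ii) We move along the graph. A shear over $K$ becomes a shear over $O$ after raising the level sufficiently, keeping $g$. If the new $h$ is constant on the centre, lower the level by (i), and repeat. This stops at level $0$ at the latest. The resulting model is unique, being the integral closure in $B_K$ of the ring generated by $K[g]\cap B_O$ and $K[h]\cap B_O$.

(iii) A second choice of $\mathcal B$ gives, at each $c$, the model of an edge. No vertex is constant on its centre, so its level is $0$. The canonical vertex is the one constant on the centre if the level is positive, and the one of least degree in Lemma \ref{red}(b) otherwise.

(iv) By (ii) and the Chinese remainder theorem, we may choose $g\in B$ in a frame so that it is non-constant modulo every $f-c$. Then $A=k[f,g]$, and the form of the plinth is read off over $K$.

Let $n\geq2$, and choose an edge at $A$ whose model has least level. We claim that $r\notin k(g)$ on the centre. At level $0$ this follows from Lemma \ref{red}, since in case (b) no vertex has a simple pole at the places considered there. At positive level the centre is a line, so $r\in k(g)$ would give $r\in g\,k[g]$. A shear would then make $h$ zero on the centre, and the level would drop. By the claim, $\ker\partial^2\cap B_O=O[g]+O[g]r$. Its elements are integral over $O$ modulo $g$.
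\end{proof}

By Lemmas \ref{good}, \ref{red} and \ref{models}(iii), if one toric function bordering $f$ is good, then all are. In that case we call $f$ {\it good}.

\begin{lem}\label{cartier}
Let $f$ be good, let $A=k[f,g]$ be a kernel, and suppose $\partial r=fg$. Then there is a toric function, monomial in $f,g,r$, which borders both $f$ and $g$. In particular $g$ is good.
\end{lem}

\begin{proof}
We have $B\subset k[f^{\pm1},g^{\pm1},r]$ and $\Omega=r\,\frac{df}f\wedge\frac{dg}g\wedge\frac{dr}r$. Let $\nu(b)\in\Z^3$ be the leading exponent of $b$ for the lexicographic order $r\gg g\gg f$. Let $\Sigma=\nu(B\setminus\{0\})$, let $\sigma$ be its closed cone, and put $R=\nu(r)$.

Modulo $g$, the element $r$ is integral over $k[f]$. This is Lemma \ref{models}(iv) if $n\geq2$; if $n=1$, then $r\in A+gB$. Modulo $f$ it is algebraic over $k[g]$, since $\partial$ is non-zero modulo $f$ and kills $g$ and $r$ there. So $\Sigma$ contains the exponents of $f$, $g$, some $r^i/g$ and some $r^jg^l/f$. It follows that $R$ is interior to $\sigma$.

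We claim that $m-R\in\Sigma$ for every lattice point $m$ interior to $\sigma$. Choose finitely many elements of $B$, including $f,g,r$, whose exponents span a cone with $m$ in its interior. For large primes $\ell$, some product $b$ of $O(\ell)$ of them has $\nu(b)=\ell m-R$. Take a general reduction to a finite field of characteristic $\ell$, and apply the Cartier operator to $b\,\Omega$. We get $b'\Omega$, where $b'$ is a polynomial of degree bounded independently of $\ell$. By the formula for $\Omega$, the Laurent polynomial $b'r$ is the $\ell$-th root of the sum of the terms of $br$ with exponents divisible by $\ell$. So $\nu(b')=m-R$. The set of leading exponents of polynomials of bounded degree is unchanged by general reduction. This proves the claim.

Thus $\Sigma=\sigma\cap\Z^3$. The claim also shows that the concave function
$$\psi(m)=\max\{\lambda\mid m-\lambda R\in\sigma\}$$
is integral on $\Z^3$. We conclude as for the Thurston norm \cite{Th}. Directional derivatives of $\psi$ at lattice points are again integral. Iterating, we find an integral supporting linear form at each lattice point. These forms are bounded, hence finite in number, so $\sigma$ is rational polyhedral. Remark \ref{lex} now gives a toric function, which we may take monomial in $f,g,r$.

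By Corollary \ref{cox}, $\sigma$ is simplicial, and $f,g$ span a facet. So the fractional ideal of top coefficients of the elements of $r$-degree $j$ has a principal initial ideal, and is itself principal. It contains $1$ and lies in $k[f^{\pm1},g^{\pm1}]$, so it is generated by a monomial. Choose lifts with monomial top coefficients. Then all drops have positive $r$-exponent, and both $\deg_r+\epsilon\deg_g$ and $\deg_r+\epsilon\deg_f$ are admissible.
\end{proof}

\begin{lem}\label{share}
Let a kernel $A$ contain a good polynomial $f$. Then every basic $f'\in A$ is good. If moreover a finite group $G$ preserves $A$, then either $G$ is linearizable, or it preserves $k[f']$ for some good $f'\in A$.
\end{lem}

\begin{proof}
We may assume that there is a basic $f'\in A$ with $k[f']\neq k[f]$. Write $A=k[f,g]$ as in Lemma \ref{models}(iv), and let $\pi$ be the plinth. The part of $\pi=0$ not contained in fibres of $f'$ is empty, or is a reduced irreducible curve of degree one over $k[f']$. A fibre of $f$ is not a fibre of $f'$. So, up to a scalar and a translation of $f$, $\pi$ is $1$, $f$, $g$ or $fg$.

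If $\pi=1$, then $B=A^{[1]}$, and $f'$ is a variable of $A$ by \cite{RS}. So $f'$ is good. A finite group preserving $A$ is linearizable on $A$, and averaging gives a semi-invariant slice.

If $\pi=fg$, then $k[f']=k[g]$, and $g$ is good by Lemma \ref{cartier}. The generic fibres of $f$ and $g$ have coprime degrees, both at least two. So $G$ preserves $k[f]$.

Otherwise $\pi$ is a variable of $A$, it is good by Lemma \ref{cartier}, and $G$ preserves $k[\pi]$. Either $k[f']=k[\pi]$, or $\pi=0$ is a section of $f'$ and $A=k[\pi,f']$. In the latter case apply Lemma \ref{cartier} again.
\end{proof}

\subsection{Proof of Theorem A}

\begin{prop}\label{stable}
Let $f$ be good. If a finite group $G$ preserves $k[f]$ and a kernel $A\ni f$, then $G$ is linearizable.
\end{prop}

\begin{proof}
The ring $\mathcal B$ is $G$-stable. We may take $f$ semi-invariant, consistently with Lemma \ref{red}(b). By averaging, choose semi-invariants $g,r$ with $A=k[f,g]$ and $\partial r\in K^*g$. Normalize $r$ so that its minimal polynomial $P$ modulo $g$ has no term in $r^{n-1}$. Then $h=P(r)/g$ is also semi-invariant.

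A {\it word} is a sequence $\phi_1,\dots,\phi_l\in K[T]$. It acts on this frame by the successive shears, each followed by a swap. The frames stay semi-invariant if each coefficient of each $\phi_i$ is a semi-invariant of a prescribed character. We then call the word equivariant.

Fix $c\in k$, with stabilizer $G_c$. We claim that some $G_c$-equivariant word leads to a frame which, after rescaling by powers of $t$, generates $\mathcal B_O$. Rescale our frame so that it generates the model of its edge. If $n=1$, this may also require translations, which are shears and can be averaged.

Suppose the level is positive. In the special fibre, both $k[g]$ and the canonical vertex are $G_c$-stable. By Theorem \ref{graph}, so is each vertex of the shortest path between them. This path is therefore traced by equivariant shears with coefficients in $k$. (A neighbour determines the shear if $n\geq2$, and determines it up to a constant if $n=1$.) Apply the same shears in the model, until $h$ vanishes on the centre. By Lemma \ref{models}(i) the level drops. This proves the claim.

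Outside a finite $G$-stable set of points $c$, the initial frame already generates $\mathcal B_O$. Choose a word at one point of each orbit in this set, and transport it by $G$. By appending zeros, give all these words the same length. By the Chinese remainder theorem and averaging, there is a $G$-equivariant word whose coefficients approximate the given ones at these points and are integral elsewhere. If the approximation is close enough, the rescaled final frames agree modulo $t\mathcal B_O$. The new frame then generates $\mathcal B_O$, since it generates $B_K$ and gives the same special fibre.

After a global rescaling we thus have a semi-invariant frame $(g',h',r')$ which generates $\mathcal B$. For the kernel $k[f,g']$, the element $\partial r'$ is $g'$ or $fg'$, up to a constant. Apply Lemma \ref{cartier} to $fr'$ or $r'$. It gives a good $G$-invariant toric function, and Proposition \ref{pos} completes the proof.
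\end{proof}

The following statement contains Theorem A.

\begin{thm}\label{thmA}
If a finite group $G\subset\Aut_k(B)$ is not linearizable, then it preserves $k[f]$ for some good $f$, and it preserves no kernel containing $f$.
\end{thm}

\begin{proof}
Take the chain of Proposition \ref{path}. We show by induction that each $\delta_i$ is either positive and adjacent to a good toric function, or has a good polynomial in $B_{\delta_i}$. This is clear for $\delta_0$.

Consider a step of kind (i). Its toric function is good, by Proposition \ref{vertex}(i) if $\delta_i$ is positive, and by Lemmas \ref{border} and \ref{share} otherwise. The assertion for $\delta_{i+1}$ follows, using Lemma \ref{border} if it is not positive. In a step of kind (ii), the common basic polynomial is good by Lemma \ref{share}.

By Proposition \ref{pos}, $\delta_l$ is not positive. So the $G$-stable ring $B_{\delta_l}$ is either $k[f]$ with $f$ good, or a kernel containing a good polynomial. Now apply Lemma \ref{share} and Proposition \ref{stable}.
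\end{proof}

\section{Theorem B: Linearization}\label{SB}

\begin{thm}\label{thmB}
Every finite abelian group $G\subset\Aut_k(B)$ without elements of order four is linearizable.
\end{thm}

\begin{proof}
Suppose not. Take $f$ as in Theorem \ref{thmA}, semi-invariant, with generic fibre of degree $n$. The group fixes no vertex of $B_K$, so by Theorem \ref{graph} it preserves a block. If $n=1$, the $G$-module $(K+Kg+Kh)/K$ contains a non-zero semi-invariant, which gives a fixed vertex. Hence $n\geq2$.

\smallskip\noindent
{\bf Step 1:} $G$ preserves an edge. This is clear for $n\geq3$, so let $n=2$. The block is the conic of isotropic lines in $V=Kg+Kh+Kr$. Let $G_1$ be the subgroup fixing $f$. If it acted trivially on the conic, the conic would descend to $K^G$, and Tsen's theorem would give a fixed vertex. So some $\gamma\in G_1$ acts on $V$ as a non-trivial rotation, up to sign.

Fix $c$, and choose an edge of the block whose model has least level. Then $g,h,r$ are linearly independent on the centre. Indeed, constant linear shears and swaps would turn a relation into $h=0$ or $r=0$. At level $0$, both are excluded by Lemma \ref{red}. At positive level, either makes $g$ or $h$ vanish on the centre, and so lowers the level.

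Thus $V\cap B_O=Og+Oh+Or$. This lattice is $\gamma$-stable, and is unimodular for a multiple of the quadratic form. So the discriminant of the plane of rotation has even order at every $c\in k$, and is a square in $K$. The two isotropic lines of this plane are therefore defined over $K$. They form a $G$-stable edge, since $G$ is abelian.

\smallskip\noindent
{\bf Step 2:} Some element of $G$ reverses this edge. As there is no element of order four, an odd power of it is an involution $\theta$ which reverses the edge.

Let $c$ be fixed by $\theta$, and consider the special fibre of the model of the edge at $c$. If $n\geq3$, then $\theta$ reverses an edge of its tree, and so fixes no vertex. If $n=2$, then $\theta$ and $\gamma$ preserve a block and have no common fixed vertex in it, hence none at all. By Lemma \ref{models}(iii), the model is $B_O$.

\smallskip\noindent
{\bf Case I:} $\theta f=f$. Then this holds for all $c$. So $B=k[f,g,h,r]$ for a frame of the edge, and the curve $P=0$ is a line, as in Lemma \ref{red}. The group preserves $kg+kh$, the ring $k[f,r]$ and the line $kP$. By Theorem \ref{AMS} and averaging, $k[f,r]=k[P,Q]$ with $Q$ semi-invariant. Hence $B=k[g,h,Q]$ and $G$ is linearizable, a contradiction.

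\smallskip\noindent
{\bf Case II:} $\theta f=-f$. The model at $0$ is $B_O$. The exceptional point of Lemma \ref{red}(b) would be fixed by $\theta$, so we are in case (a) of that lemma.

Take a frame of our edge obtained from the frame of Lemma \ref{red}(a) by shears and swaps. It has the same polynomial $P(r,f)$, and $\Omega$ is a constant multiple of $df\wedge dg\wedge dr/g$. Since $\theta^*\Omega=\pm\Omega$ and $P$ has no term in $r^{n-1}$, we get $\theta r=\lambda r$ with $\lambda=\pm1$.

The edge has level $0$ at $c=0$. So after rescaling $g$ and $h$ inversely, we have $\theta g=uh$, with $u\in K$ a unit at $0$. Then $\theta h=g/\theta(u)$, and
$$P(\lambda r,-f)=\frac{u}{\theta(u)}\,P(r,f).$$
Comparing leading coefficients shows that $u/\theta(u)$ is constant. Its value at $0$ is $1$. So $P$ is invariant under $(r,f)\mapsto(\lambda r,-f)$.

This involution acts non-trivially on the line $P=0$, and so has exactly one fixed point there. If $\lambda=-1$, that point is the origin, where the even polynomial $P$ is singular. This is impossible. If $\lambda=1$, then $P(r,0)$ has exactly one root. The root is simple, because $\partial P/\partial f$ vanishes there. Hence $n=1$, a contradiction.
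\end{proof}

\begin{rem}
{\em An action is defined over a countable subfield, and the existence of a linearization of given degree is expressed by polynomial equations. So Theorem B holds over every algebraically closed field of characteristic zero.}
\end{rem}

\section{Applications}\label{app}

Theorem B settles two special cases of the Abhyankar-Sathaye embedding problem.

\begin{prop}
Let $F\in B$ be irreducible. If the surface $F=0$ is fixed pointwise by a non-trivial automorphism of finite order, then $F$ is a variable.
\end{prop}

\begin{proof}
A power of the automorphism has prime order, and is linear in suitable variables. Its fixed locus is a proper linear subspace containing the surface.
\end{proof}

The second case concerns equations with a pure power, such as those of Pham-Brieskorn rings and of the Russell cubic.

\begin{prop}
Let $n\geq2$ and $F\in k[Y,Z,T]$. If $k[X,Y,Z,T]/(X^n+F)=k^{[3]}$, then $F$ is a variable of $k[Y,Z,T]$. Consequently $X^n+F$ is a variable of $k[X,Y,Z,T]$.
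\end{prop}

\begin{proof}
Let $p$ be a prime factor of $n$, and let the $p$-th roots of unity act by scaling the image $x$ of $X$. The fixed subscheme has the ideal $(x)$. By Theorem \ref{thmB}, the ring is $k[x,y',z']$ with $y',z'$ invariant. So the ring of invariants
$$k[X_1,Y,Z,T]/(X_1^{n/p}+F)$$
is a polynomial ring having the image of $X_1$ as a variable. Repeat the argument until the exponent is $1$. Then $X_1=-F$, which proves the result.
\end{proof}

\end{document}
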